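\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{remark}
\newtheorem{note}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Hil}{\mathscr{H}}
\newcommand{\Dom}{\mathscr{D}}
\newcommand{\Form}{\mathscr{F}}
\newcommand{\Hc}{\mathsf{H}}
\newcommand{\Cone}{\mathcal{C}}
\newcommand{\Bulk}{\mathcal{B}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Lop}{\mathcal{L}}
\newcommand{\Nf}{\mathcal{N}}
\newcommand{\hs}{\mathfrak{h}}
\newcommand{\Sym}{\operatorname{Sym}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Absence of a four-body parameter]{Absence of a four-body parameter\\ for resonant bosons with zero-range interactions}
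\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider identical bosons in dimension three with zero-range interactions of infinite scattering length. For three particles the two-body boundary conditions do not determine the dynamics, and the Minlos--Faddeev Hamiltonians depend on a three-body parameter. It has been conjectured on numerical grounds that no further parameter appears for four particles. We prove this: the four-boson operator defined by the two- and three-body boundary conditions is essentially self-adjoint on functions that vanish near the total collision. Consequently, regularized four-boson Hamiltonians with arbitrary four-body forces of vanishing range converge in the strong resolvent sense whenever their three-boson counterparts converge to a Minlos--Faddeev Hamiltonian, and the limit depends on the three-body parameter alone. The proof combines a flux balance in the spectral representation of dilations with a positivity estimate for states that have no Efimov component.
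\end{abstract}
\maketitle

{\footnotesize
\emph{Keywords: Zero-range interactions; Efimov effect; Four-body problem; Essential self-adjointness.}

\emph{MSC 2020: 81Q10; 81V70; 47B25; 35J10.}\par}

\section{Introduction}

A zero-range interaction replaces a short-range potential by a boundary condition at the points where two particles meet. In dimension two this defines a self-adjoint Hamiltonian for any number of bosons \cite{DFT}. In dimension three the boundary condition fails to determine the dynamics already for three bosons. Minlos and Faddeev \cite{MF} found a one-parameter family of self-adjoint realizations, all unbounded from below (see \cite{M} for a modern account).

The question of which Hamiltonians should describe more than three bosons is the starting point of the work of Ferretti and Teta \cite{FT1}, and of the present paper. They obtain stable models by switching off the interaction of a pair when other particles come close, first for a Bose gas with an impurity \cite{FT1} and then for identical bosons \cite{FT2}. The three-boson case is treated in \cite{BCFT}. Such a regularization involves a range and an arbitrary profile, and in \cite{FT2} also a four-body force. Zero-range models are useful because one expects these choices to be forgotten at large distances, except for a few parameters. Here we prove a statement of this kind for four bosons.

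We remove the centre of mass and set
\[
X_N=\Big\{x\in(\R^3)^N \,\Big|\, \sum_i x_i=0\Big\},\qquad \Hil_N=L^2_{\rm sym}(X_N),\qquad R=|x|,\qquad N=3,4 .
\]
The distance from the plane $\pi_{ij}=\{x_i=x_j\}$ is $d_{ij}=|x_i-x_j|/\sqrt2$. The set where at least three particles coincide is denoted by $\Sigma$. If
\begin{equation}\label{expansion}
u=\frac{\xi}{d_{ij}}+\eta+o(1)\qquad\text{as } d_{ij}\to0,
\end{equation}
we call the functions $\xi$ and $\eta$ on $\pi_{ij}$ the \emph{charge} and the \emph{regular part} of $u$. The Hamiltonian acts as $-\Delta$ off the planes, and the interaction with infinite scattering length is the condition $\eta=0$.

For $N=3$ write $x=\rho\,\Omega$ with $\Omega\in\Sp^5$. The Minlos--Faddeev Hamiltonian $K_\kappa$ is selected by the further condition that, for $\rho\to0$, the leading term of $u$ is a multiple of
\begin{equation}\label{threebody}
\psi_\kappa=\rho^{-2}\sin\big(s_0\ln(\kappa\rho)\big)\,\varphi_0(\Omega).
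\end{equation}
Here $s_0\simeq1.006$ and $\varphi_0$ are Efimov's exponent and angular function \cite{E}, recalled in lemma~\ref{spectrum}. The \emph{three-body parameter} $\kappa>0$ is defined modulo powers of $e^{\pi/s_0}$.

For $N=4$ one imposes \eqref{threebody} at each triple collision, and the question is whether yet another condition is needed at $R=0$. Amado and Greenwood \cite{AG} argued that the Efimov effect has no four-body analogue. Platter, Hammer and Mei\ss ner \cite{PHM} found numerically that no four-body force is needed to remove the cutoff. The universal description of four bosons in \cite{SDG,D} rests on this absence of a four-body parameter. Other authors have argued for an independent four-body scale \cite{YTDF,HYTDF}. We refer to \cite{WLKK} for the present state of the computations. The issue is a real one, since for three fermions and a light particle numerical work indicates that a four-body parameter does appear at suitable mass ratios \cite{CMP}. To our knowledge, no mathematical result on the bosonic question was available.

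We prove that a boundary condition at $R=0$ is neither needed nor possible. The mechanism is the following. The three-body subsystems have arbitrarily deep bound states, so a collapsing four-body state loses probability at every scale by emitting a trimer and a fast atom. Only a state that never couples to the Efimov function $\varphi_0$ could avoid this loss, and we show that such states feel a centrifugal barrier which keeps them away from the origin.

\medskip
\noindent We use the following notation.

\noindent - $C$ and $c$ are positive constants that may change from line to line. Decimal numbers in formulas are exact, unless preceded by $\simeq$.

\noindent - Inner products are antilinear in the first argument, and $\langle\sigma\rangle=(1+\sigma^2)^{1/2}$.

\noindent - For a function $V$ on $\R$ with values in a Hilbert space, $\hat V$ is its unitary Fourier transform and $\|V\|_{\pm}=\|\langle\sigma\rangle^{\pm1/2}\hat V\|_{L^2}$ is its norm in $H^{\pm1/2}$.

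\noindent - Functions on $X_N$ are symmetric under permutations of the particles, unless they are explicitly symmetrized.

\section{Main results and strategy of the proof}

We first define the two-body interaction away from $\Sigma$. We use a weighted Dirichlet form, an idea due to Albeverio, H\o egh-Krohn and Streit \cite{AHS}. The function $J=\prod_{i<j}d_{ij}^{-1}$ has zero regular part, and $\mathcal V=-\Delta J/J$, computed off the planes, is locally bounded on $X_N\setminus\Sigma$. Let $\Form$ be the space of functions $u=J\phi$ such that $\phi\in H^1_{\rm loc}$ and $J\phi,\,J\nabla\phi\in L^2_{\rm loc}$ on $X_N\setminus\Sigma$. Let $\Form_c$ be the subspace of those with compact support in $X_N\setminus\Sigma$, and put
\begin{equation}\label{form}
Q(J\phi_1,J\phi_2)=\int J^2\big(\nabla\bar\phi_1\cdot\nabla\phi_2+\mathcal V\,\bar\phi_1\phi_2\big),\qquad Q[u]=Q(u,u).
\end{equation}
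For $u\in\Form$ we write $\Hc u=f$ if $Q(v,u)=\langle v,f\rangle$ for all $v\in\Form_c$. This is the weak formulation of $-\Delta u=f$ off the planes together with $\eta=0$ (see section~\ref{contact}). The operator $K_\kappa$ is the closure of $\Hc$ on the span of $\{u\in\Form_c\,|\,\Hc u\in L^2\}$ and $\zeta(\rho)\psi_\kappa$, where $\zeta$ is a smooth cutoff equal to $1$ near $0$. It is self-adjoint in $\Hil_3$.

Now let $N=4$. For each particle $l$ set $y_l=\frac{2}{\sqrt3}x_l$ and $\rho_l^2=R^2-|y_l|^2$, so that $\rho_l$ is the hyperradius of the other three particles. The cones
\[
\Cone_l=\{\rho_l^2<R^2/3\}=\{|x_l|^2>R^2/2\}
\]
are disjoint, and the planes $\pi_{il}$ meet $\overline{\Cone_l}$ only at the origin. We omit the index when $l=4$ and use the orthogonal coordinates $x=(\rho\,\Omega,y)\in X_3\times\R^3$. A function $v$ supported in $\Cone$ and symmetric in the first three particles is extended to the four cones by symmetry, and the result is denoted by $\Sym v$.

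We define $S_\kappa$ as the restriction of $\Hc$ to $\Dom_0+\Dom_\kappa$, where
\begin{equation}\label{core}
\begin{split}
\Dom_0&=\{u\in\Form_c\,|\,\Hc u\in L^2\},\\
\Dom_\kappa&=\operatorname{span}\big\{\Sym(\zeta\psi_\kappa\otimes a)\,\big|\;a\in C_c^\infty(\R^3),\ \operatorname{supp}(\zeta\psi_\kappa\otimes a)\subset\Cone\big\}.
\end{split}
\end{equation}
This is a densely defined symmetric operator in $\Hil_4$. The functions in its domain satisfy the two- and three-body boundary conditions and vanish near $R=0$. Our main result is the following.

\begin{theo}\label{main}
For every $\kappa>0$ the operator $S_\kappa$ is essentially self-adjoint.
\end{theo}

Thus $H_\kappa:=\overline{S_\kappa}=S_\kappa^*$ is the only four-boson Hamiltonian compatible with $K_\kappa$. It is unbounded from below. By uniqueness it inherits the discrete scale invariance of $K_\kappa$: the dilation by $e^{\pi/s_0}$ intertwines $H_\kappa$ and $e^{2\pi/s_0}H_\kappa$.

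The second theorem says that $H_\kappa$ is universal. We allow two kinds of two-body interaction: either $\Hc_n=\Hc$, or
\[
\Hc_n=-\Delta+\sum_{i<j}\varepsilon_n^{-2}\,\mathsf v(d_{ij}/\varepsilon_n),\qquad\varepsilon_n\to0 .
\]
In the second case $\mathsf v=\Delta j/j$ for a positive radial $j\in C^2(\R^3)$ that equals $1/|x|$ for $|x|\ge1$. In other words, $\mathsf v$ is a radial potential of finite range with a zero-energy resonance and no bound state.

Let $r_n\to0$, and let $K_n$ and $H_n$ be self-adjoint operators in $\Hil_3$ and $\Hil_4$ with the following properties.
\begin{itemize}
\item[(a)] They extend $\Hc_n$, defined on the functions $u$ with $u,\Hc_nu\in L^2$ and compact support in $\{\rho>r_n\}$ and in $\{\min_l\rho_l>r_n\}$, respectively.
\item[(b)] If $k\in\Dom(K_n)$, $a\in C_c^\infty(\R^3)$ and $k\otimes a$ has compact support in $\Cone\cap\{R>r_n\}$, then $\Sym(k\otimes a)\in\Dom(H_n)$ and $H_n\Sym(k\otimes a)=\Sym(K_nk\otimes a-k\otimes\Delta a)$.
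\end{itemize}
These conditions say that $K_n$ and $H_n$ contain the same three-body force, of range at most $r_n$. Nothing is assumed on $H_n$ in $\{R\le r_n\}$. The four-body force may be non-local, of either sign and of any strength.

\begin{theo}\label{universal}
Assume (a) and (b). If $K_n\to K_\kappa$ in the strong resolvent sense, then $H_n\to H_\kappa$ in the strong resolvent sense. In particular $e^{-itH_n}\to e^{-itH_\kappa}$ strongly for every $t\in\R$.
\end{theo}

The three-body hypothesis is the limit cycle of Bedaque, Hammer and van Kolck \cite{BHK}. In section~\ref{cycle} we verify it, for $\Hc_n=\Hc$, for a class of rescaled regularizations. This class contains the position-dependent boundary condition of \cite{BCFT,FT1}, with any coupling above the critical value and any profile equal to $1$ near the origin. For these models the conclusion of theorem~\ref{universal} is therefore unconditional, and the coupling, the profile and the range survive only through the number $\kappa$.

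\begin{note}
We do not treat finite scattering length or $N\ge5$, and we do not verify the three-body hypothesis for the potentials $\mathsf v$. Strong resolvent convergence gives no information on the position of four-body resonances. Models in which the three-body range stays finite while a four-body scale shrinks are not covered, because their deep three-body levels are cut off. Neither is the four-body force of \cite{FT2}, which acts between distant pairs.
\end{note}

We now outline the proof of theorem~\ref{main}. Write $u=R^{-7/2}U(t,\cdot)$ with $t=\ln R$. The equation $\Hc u=zu$ becomes
\begin{equation}\label{cylinder}
-U''+\Lambda U=ze^{2t}U,
\end{equation}
where $\Lambda$ is $-\Delta_{\Sp^8}+\frac{49}4$ with the two-body boundary conditions. The Mellin transform is the classical tool near a conical point \cite{Ko}. Here it does not diagonalize the problem, since the three-body condition depends on $t$. Moreover $\Lambda$ is unbounded from below, so \eqref{cylinder} has infinitely many open channels.

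In section~\ref{reduction} we show that near a triple collision all three-body channels other than $\varphi_0$ are strongly repulsive. In section~\ref{waves} we describe $\Lambda$ in each partial wave by two boundary values, the amplitudes of the waves entering and leaving the triple collisions.

Section~\ref{key} contains the key estimate: $\Lambda>1$ on functions with no Efimov component in the cones. It is proved by means of an explicit positive supersolution.

In section~\ref{deficiency} we use the fact that a wave entering a triple collision with Mellin frequency $\sigma$ leaves it with frequency $\sigma+2s_0$. This one-sided shift reflects the positivity of the three-body contact in the virial theorem \cite{BKP}. It yields a flux balance and an estimate of Carleman type. In section~\ref{proofs} we deduce that a deficiency vector carries no flux through the origin, and we prove both theorems. The appendix collects standard facts on $\Hc$ and treats the three-body limit.

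\section{Reduction to a three-body problem}\label{reduction}

Let $\A_3$ and $\A_4$ be the forms of $-\Delta_{\Sp^5}+4$ and $-\Delta_{\Sp^8}+\frac{49}4$ on the unit spheres of $X_3$ and $X_4$, defined through the weight $J$ as in \eqref{form}. Since $\Sp^5$ does not meet $\Sigma$, the form $\A_3$ is closed and has discrete spectrum. We denote its eigenvalues by $\nu^2$. The eigenvalue equation below is Efimov's \cite{E}, and its roots are known numerically (see \cite{WC}). We need a rigorous bound.

\begin{lemma}\label{spectrum}
The lowest eigenvalue $-s_0^2<0$ of $\A_3$ is simple, and its normalized eigenfunction $\varphi_0$ is positive and rotation invariant. All other eigenvalues satisfy $\nu>11/4$.
\end{lemma}

\begin{proof}
On $\Sp^5$ write $d_{ij}=\cos\tau_{ij}$, and let $n_{ij}\in\Sp^2$ be the direction from the midpoint of the pair to the third particle. Let $Y$ be a spherical harmonic of degree $\ell$, and let $f$ solve
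\[
-f''+\frac{\ell(\ell+1)}{\sin^2\tau}f=\nu^2f,\qquad f\sim c\,\tau^{\ell+1}\quad(\tau\to0).
\]
The function $Z=\sum_{i<j}f(\tau_{ij})Y(n_{ij})/(\sin\tau_{ij}\cos\tau_{ij})$ solves $(-\Delta_{\Sp^5}+4-\nu^2)Z=0$ off the planes. On $\pi_{12}$ one has $\tau_{13}=\tau_{23}=\pi/6$ and $n_{13}=n_{23}=-n_{12}$. Hence $Z$ has charge $f(\frac\pi2)Y$ and regular part $-E_\ell Y$, where
\[
E_\ell=f'(\tfrac\pi2)-(-1)^\ell\tfrac8{\sqrt3}f(\tfrac\pi6).
\]
Consider an eigenfunction with eigenvalue $\nu^2\le(11/4)^2$ and charge $\xi$. Testing against $Z$ and using \eqref{greenplane}, we get $E_\ell\langle\xi,Y\rangle=0$. If $\xi=0$, the same formula shows that the eigenfunction is an ordinary spherical harmonic. As $\nu^2<9$ it is then constant, which contradicts $\eta=0$. So $E_\ell=0$ for some $\ell$.

For $\ell=0$ the equation reads $\cos\frac{\nu\pi}2=\frac8{\sqrt3}\nu^{-1}\sin\frac{\nu\pi}6$. For $0\le\nu\le3$ the right side is at least $\frac8{3\sqrt3}>1$. For $\nu=is$ the equation becomes $s\cosh\frac{\pi s}2/\sinh\frac{\pi s}6=\frac8{\sqrt3}$. The left side increases from $6/\pi$ to $\infty$, so there is exactly one root $s_0>0$.

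For $\ell\ge1$ put $f=g\sin^{\ell+1}\tau$. Then
\[
(g'\sin^{2\ell+2}\tau)'=\big((\ell+1)^2-\nu^2\big)\,g\sin^{2\ell+2}\tau .
\]
If $\nu^2\le(\ell+1)^2$, then $g$ is positive and non-decreasing, which gives $E_\ell>0$ for odd $\ell$. For even $\ell\ge2$ it gives
\[
\frac{f'(\pi/2)}{f(\pi/6)}\ge\frac{23}{16}\int_{\pi/4}^{\pi/2}(2\sin^2\tau)^{\ell+1}d\tau\ge\frac{23}{16}\Big(\frac{5\pi}8+\frac{11}6\Big)>5>\frac8{\sqrt3}.
\]
It remains to consider $\ell=1$ and $2<\nu\le11/4$. Here
\[
f(\tau)=\frac{\cot\tau\,\sin\nu\tau-\nu\cos\nu\tau}{\nu(\nu^2-1)}=\frac1{\sin\tau}\int_0^\tau\sin\phi\,\frac{\sin\nu\phi}\nu\,d\phi .
\]
On this interval $f(\frac\pi6)$ decreases with $\nu$, while $-f'(\frac\pi2)=-\nu^{-1}\sin\frac{\nu\pi}2$ increases. At $\nu=11/4$ one has $-f'(\frac\pi2)<0.337$ and $\frac8{\sqrt3}f(\frac\pi6)>0.347$. Hence $E_1>0$.

Therefore $\nu=is_0$ and $\xi$ is constant. The eigenspace is spanned by the corresponding $Z$, which is positive.
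\end{proof}

In the cone $\Cone$ let $P$ be the projection onto $\varphi_0$ in the variable $\Omega$. Only the planes of the first three particles meet $\Cone$. Applying \eqref{substitution} with $Z=\rho^3/(d_{12}d_{13}d_{23})$, we obtain for $v$ supported in $\Cone\setminus\Sigma$
\begin{equation}\label{separation}
Q[v]=\|\nabla_{\rho,y}v\|^2+\int\rho^{-2}(\A_3-4)[v(\rho\,\cdot,y)]\,\rho^5d\rho\,dy,\qquad\nabla_{\rho,y}=(\partial_\rho,\nabla_y).
\end{equation}
In particular $P$ commutes with $\Hc$ in $\Cone$. By lemma~\ref{spectrum}, $\A_3-4\ge\frac{57}{16}$ on the range of $1-P$.

Write $\rho=R\sin\alpha$. We fix a smooth function $\vartheta(\alpha)$, equal to $1$ near $0$ and supported in $\{\sin^2\alpha<1/3\}$, and set
\[
u^E=\Sym(\vartheta Pu),\qquad u^\perp=\vartheta(1-P)u .
\]

\begin{lemma}\label{local}
Let $O'\Subset O\Subset X_4\setminus\{0\}$ be open spherical shells. If $u\in\Form$ and $u,\Hc u\in L^2(O)$, then
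\[
\|u^\perp/\rho\|_{O'}^2+\|\nabla_{\rho,y}u^\perp\|_{O'}^2+\|\partial_R(u-u^E)\|_{O'}^2\le C\|u\|_O\big(\|u\|_O+\|\Hc u\|_O\big).
\]
\end{lemma}

\begin{proof}
Let $v=(1-P)u$, and let $\zeta$ be the product of $\vartheta$ and a radial cutoff supported in $O$. Put $m=\min(1,\rho/\epsilon)$, so that $|\nabla m|\le m/\rho$. We apply \eqref{ims} and \eqref{separation} with the cutoff $\zeta\,(m-\epsilon')_+$ and let $\epsilon'\to0$. This gives
\[
\|\nabla_{\rho,y}(\zeta mv)\|^2+\tfrac{57}{16}\|\zeta mv/\rho\|^2\le\|\zeta v\|\,\|\zeta\Hc v\|+2\|\zeta mv/\rho\|^2+2\|v\nabla\zeta\|^2 .
\]
The norm $\|\zeta mv/\rho\|$ is finite and can be absorbed. Letting $\epsilon\to0$ bounds the first two terms in the statement.

Finally $u-u^E=(1-\Sym\vartheta)u+\Sym u^\perp$. The first summand is supported away from $\Sigma$. There \eqref{ims} controls $J\nabla\phi$, and hence $R\,\partial_Ru=J\,R\,\partial_R\phi-6u$.
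\end{proof}

\section{Partial waves decomposition}\label{waves}

The operator $S_\kappa$ commutes with rotations, so its deficiency spaces split according to the angular momentum. We fix the quantum numbers $(L,M)$ and denote the corresponding subspace of $L^2_{\rm sym}(\Sp^8)$ by $\hs$. Constants may depend on $L$.

Let $\Dom(\Lambda)$ be the set of $\Phi\in\hs$ such that $R^{-7/2}\Phi\in\Form$ and $\Hc(R^{-7/2}\Phi)=R^{-11/2}\Lambda\Phi$ for some $\Lambda\Phi\in\hs$. No condition is imposed on $\Sigma$, and $\Lambda$ is closed. In the cap $\Cone\cap\Sp^8$ we have
\[
P\Phi=\frac{g(\alpha)}{\sin^{5/2}\alpha\,\cos\alpha}\,\varphi_0(\Omega)\,Y_{L}^M(y/|y|),\qquad\|P\Phi\|^2=\int|g|^2d\alpha,
\]
and $\Lambda$ acts on the \emph{Efimov component} $g$ as
\[
-\partial_\alpha^2-\frac{s_0^2+1/4}{\sin^2\alpha}+\frac{L(L+1)}{\cos^2\alpha}.
\]
Thus $k=-g''-(s_0^2+\frac14)g/\alpha^2$ belongs to $L^2$. Variation of constants gives
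\begin{equation}\label{boundaryvalues}
g=\alpha^{1/2}\big(B_+\alpha^{is_0}+B_-\alpha^{-is_0}\big)+g_1,\qquad|g_1|+\alpha|g_1'|\le C\alpha^{3/2}\|k\|_{L^2(0,\alpha)} .
\end{equation}
This defines the boundary values $B_\pm=B_\pm\Phi\in\C$.

\begin{lemma}\label{angular}
Let $\Phi,\Psi\in\Dom(\Lambda)$.
\begin{itemize}
\item[i)] $\langle\Psi,\Lambda\Phi\rangle-\langle\Lambda\Psi,\Phi\rangle=8is_0\big(\overline{B_+\Psi}\,B_+\Phi-\overline{B_-\Psi}\,B_-\Phi\big)$.
\item[ii)] If $|\Re s|\le2$ and $\sigma=\Im s$, then $|B_\pm\Phi|\le C\langle\sigma\rangle\|\Phi\|+C\langle\sigma\rangle^{-1}\|(\Lambda-s^2)\Phi\|$.
\item[iii)] With the graph norm, $\Dom(\Lambda)$ is compactly embedded in $\hs$.
\end{itemize}
\end{lemma}

\begin{proof}
By lemma~\ref{local}, $\Phi^\perp/\rho$ and $\partial_\alpha\Phi^\perp$ are bounded in $L^2$ by the graph norm. Let $m_\epsilon$ be a smooth cutoff that vanishes for $\alpha<\epsilon$ in each cap and equals $1$ outside $\{\alpha<2\epsilon\}$. Then
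\[
\langle m_\epsilon\Psi,\Lambda\Phi\rangle-\langle\Lambda\Psi,m_\epsilon\Phi\rangle=4\int_{\Cone\cap\Sp^8}m_\epsilon'\,\big(\bar\Psi\,\partial_\alpha\Phi-\Phi\,\partial_\alpha\bar\Psi\big).
\]
As $\epsilon\to0$, the contribution of the range of $1-P$ vanishes. That of $P$ converges to the Wronskian computed from \eqref{boundaryvalues}. This proves i).

Taking the norm of \eqref{boundaryvalues} in $L^2(0,\epsilon)$ gives $|B_\pm|\le C(\epsilon^{-1}\|g\|+\epsilon\|k\|)$. Moreover $\|k\|\le\|(\Lambda-s^2)\Phi\|+C\langle\sigma\rangle^2\|\Phi\|$. The choice $\epsilon=c/\langle\sigma\rangle$ proves ii).

The unit ball of the graph norm is precompact in $L^2$ away from $\Sigma$, by section~\ref{contact}. On $\{\alpha<\epsilon\}$ its elements have norm at most $C\epsilon$, by \eqref{boundaryvalues} and the bound on $\Phi^\perp/\rho$. This proves iii).
\end{proof}

\section{Key estimates}\label{key}

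We work on the unit sphere, where $\sum_{i<j}d_{ij}^2=2$ and $\sum_l\rho_l^2=\frac83$. Let
\[
\Bulk=\Sp^8\setminus\textstyle\bigcup_l\Cone_l=\{\rho_l^2\ge\frac13\text{ for all }l\},\qquad\Lop=-\Delta_{\Sp^8}+\frac{45}4 .
\]
We define
\begin{equation}\label{super}
w=\sum_{ij|kl}G(d_{ij},d_{kl})-2.68-0.39\sum_l\rho_l^{-4},\qquad G(p,q)=\frac1{pq}+\frac5{16}\Big(\frac pq+\frac qp\Big)+\frac38\,pq,
\end{equation}
where the first sum runs over the three splittings of the particles into two pairs. On the face $\{\rho^2=\frac13\}$ we denote by $\partial$ the derivative with respect to $\ln\rho$ along the sphere, at fixed $\Omega$ and $y/|y|$. It is a positive constant times the outer normal derivative of the cap.

\begin{lemma}\label{supersolution}
The function $w$ has the following properties.
\begin{itemize}
\item[i)] In $\Bulk$, off the planes, $w>0$ and $\Lop w>0$.
\item[ii)] The regular part of $w$ on $\pi_{ij}\cap\Bulk$ is non-positive.
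\item[iii)] On the face $\{\rho^2=\frac13\}$ one has $\partial w\le\frac95w$.
\end{itemize}
\end{lemma}

\begin{proof}
\emph{Proof of i).} For a given splitting, $p=d_{ij}$ and $q=d_{kl}$ are the lengths of two orthogonal three-dimensional components of $x$. Hence $m=p^2+q^2\le1$, and the three values of $m$ add up to $2$. It follows that $\sum pq\le1$ and $\sum G\ge9+\frac{15}8$. In $\Bulk$ we have $\rho_l^{-4}\le13-12\rho_l^2$, so $\sum\rho_l^{-4}\le20$. Therefore $w>0$.

If $f$ is homogeneous of degree $k$ in $\R^9$, then $\Lop f=-\Delta f+((k+\frac72)^2-1)f$ on the sphere. This gives
\[
\Lop G=\frac{177}{64}\,\frac m{pq}+\frac{351}{32}\,pq,\qquad\Lop\rho_l^{-4}=-\frac34\rho_l^{-4}.
\]
For fixed $m\le1$ the first expression decreases in $pq\in(0,m/2]$, because $4\cdot\frac{177}{64}\ge\frac{351}{32}$. Thus $\sum\Lop G\ge6\cdot\frac{177}{64}+\frac{351}{32}=\frac{441}{16}$. By convexity $\sum\rho_l^{-4}\ge9$, and we obtain
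\[
\Lop w\ge27.5625+2.6325-30.15>0 .
\]

\emph{Proof of ii).} The term $G(d_{12},d_{34})$ is odd in $d_{12}$ and has no regular part on $\pi_{12}$. On this plane put $p=d_{13}=d_{23}$, $q=d_{14}=d_{24}$, $v=pq$ and $m=p^2+q^2\in[2v,1]$. Then $\rho_4^2=\frac43p^2$, $\rho_3^2=\frac43q^2$ and $\rho_1^2=\rho_2^2=\frac23(2-m)$. The regular part is therefore
\[
\eta=\frac2v+\frac{5m}{8v}+\frac{3v}4-2.68-0.39\Big(\frac9{16}\,\frac{m^2-2v^2}{v^4}+\frac9{2(2-m)^2}\Big).
\]
Since $m/v^3\ge8$, this decreases in $m$, and we may take $m=2v$. Put $r=1/v$. Using $(1-v)^{-2}\ge\frac{27}4v$ and then $v\ge\frac34-\frac9{64}r$, we get
\[
-\eta\ge0.43875\,r^2-2r+1.43+2.2\,v\ge0.43875\,r^2-2.31\,r+3.08 .
\]
The last polynomial has negative discriminant, so $\eta<0$.

\emph{Proof of iii).} We proceed in three steps.

\emph{Step 1.} We describe the geometry of the face. For each splitting let $p$ be the distance inside the triple $\{1,2,3\}$, and $q$ the distance involving particle $4$. Put $b=p^2$. The three values of $b$ add up to $\frac12$.

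Take for instance $p=d_{12}$ and $q=d_{34}$. Let $z_3$ and $z_4$ be the positions of particles $3$ and $4$ relative to the centre of the triple. Then
\[
|z_3|^2=\tfrac29-\tfrac23b,\qquad|z_4|^2=\tfrac89,\qquad2q^2=|z_3-z_4|^2,\qquad\partial z_3=z_3,\qquad\partial z_4=-\tfrac12z_4 .
\]
The triangle inequality $\big|\sqrt2\,q-|z_4|\big|\le|z_3|$ reads
\begin{equation}\label{ellipse}
b\le\bar b:=(3q-1)(1-q).
\end{equation}
In particular $r:=1/q\in[1,3]$. Differentiating and using \eqref{ellipse}, we find
\begin{equation}\label{lambda}
\partial\ln p=1,\qquad\lambda:=\partial\ln q=\frac{q^2-1-b}{4q^2}\ge1-r .
\end{equation}
On the whole sphere $\rho_3^2+\rho_4^2=\frac43-\frac23(q^2-b)$. Hence on the face $Y:=\rho_3^2$ satisfies
\[
Y=1-\tfrac23(q^2-b),\qquad\partial Y=-\tfrac13(1+q^2-5b).
\]

\emph{Step 2.} We estimate the negative terms of $w$. By the last formulas,
\[
\chi:=(\tfrac95-\partial)Y^{-2}=2.8\,Y^{-2}-\tfrac13(5-8b)\,Y^{-3}.
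\]
For positive $a_1,a_2,Y$ one has $a_1Y^{-2}-a_2Y^{-3}\le4a_1^3/(27a_2^2)$. This gives $\chi\le29.27\,(5-8b)^{-2}$.

Next, $10-9q^2-15\bar b=(6q-5)^2\ge0$, which implies $\frac83b\le\frac32Y-\frac7{18}$. Hence we also have $\chi\le4.3\,Y^{-2}-\frac{37}{18}Y^{-3}\le2.79$.

Both bounds together give $\chi\le1.2+7.3\,b$. Indeed, for $b\le0.22$ we use the first one, which is convex, and check the two endpoints. For $b\ge0.22$ we use the second one. The three values of $\chi$ therefore add up to at most $7.25$. Since $(\frac95-\partial)\rho_4^{-4}=52.2$, we obtain
\begin{equation}\label{negativepart}
(\tfrac95-\partial)\Big(2.68+0.39\sum_l\rho_l^{-4}\Big)\le4.824+0.39\cdot59.45<28.01 .
\end{equation}

\emph{Step 3.} We estimate $\Gamma=(\frac95-\partial)G$. One has
\[
p\,\Gamma=\frac{2.8+\lambda}q+\frac5{16}q(2.8-\lambda)+b\Big(\frac5{16}\,\frac{0.8+\lambda}q+\frac38q(0.8-\lambda)\Big).
\]
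The coefficient of $\lambda$ is positive. By \eqref{lambda}, $p\,\Gamma\ge M_0+bM_1$, where
\[
M_0=3.8\,r-r^2+0.3125+\frac{0.5625}r,\qquad M_1=0.5625\,r-0.3125\,r^2+0.375-\frac{0.075}r<1 .
\]
Expanding the products, one verifies the identities
\begin{align*}
M_0-3.675-(1-M_1)\bar b&=(1-q)\Big(1.75+1.3\,r-0.6875\,r^2-\frac{1.8}r-\frac{0.225}{r^2}\Big),\\
M_0-2.9-(6.5-M_1)\bar b&=(3q-1)\Big(0.6875\,r^2+0.075\,r-6.5+\frac{6.05}r+\frac{0.075}{r^2}\Big).
\end{align*}
The first bracket is concave and exceeds $0.1$ at $r=1$ and at $r=2.4$. The second is increasing for $r\ge2.4$ and exceeds $0.1$ at $r=2.4$. Since $b\le\bar b$, it follows that
\[
p\,\Gamma\ge\min\{3.675+p^2,\ 2.9+6.5\,p^2\}\ge13.54\,p-25\,p^3 .
\]
For the last inequality, bound the convex functions $25p^3+p^2$ and $25p^3+6.5p^2$ from below by their tangents at $p=0.412$ and $p=0.347$. These tangents lie above $13.54\,p-3.667$ and $13.54\,p-2.872$, respectively.

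Hence $\Gamma\ge13.54-25\,b$, and the three values of $\Gamma$ add up to at least $28.12$. Comparison with \eqref{negativepart} concludes the proof.
\end{proof}

\begin{prop}\label{positivity}
There is a function $\varpi$, positive almost everywhere on $\Sp^8$, with the following property. If $R^{-7/2}\Phi\in\Form$, if $\Phi$ vanishes near $\Sigma$, and if $P\Phi=0$ in $\Cone\cap\Sp^8$, then
\[
\A_4[\Phi]-\|\Phi\|^2\ge\int\varpi\,|\Phi|^2 .
\]
\end{prop}

\begin{proof}
In the cap let $f=\rho^{3/4}|y|^{-21/10}$. Since $|y|^2\ge\frac23$ there,
\begin{equation}\label{capfunction}
\frac{\Lop f}f+\frac{57}{16\rho^2}=3.6225-\frac{2.31}{|y|^2}\ge0.15,\qquad\text{and}\qquad\partial f=\tfrac95f\ \text{ on the face.}
\end{equation}
Assume first that $\Phi/J$ is smooth and vanishes near $\Sigma$, with no condition on $P\Phi$. We integrate the spherical version of \eqref{substitution}, with $Z=w$ in $\Bulk$ and with $Z=f\rho^3/(d_{12}d_{13}d_{23})$ in the cap. In the cap $Z/J$ is smooth off $\Sigma$, and we keep only the derivatives in $\Omega$.

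In $\Bulk$ the function $w/J$ is Lipschitz and bounded away from zero, and we drop the gradient term. We first remove thin tubes around the planes, which also removes the points where two caps touch. As the tubes shrink, their boundaries contribute $-4\pi\sum\int_{\pi_{ij}\cap\Bulk}|\xi_\Phi|^2\eta_w/\xi_w$. This is non-negative by lemma~\ref{supersolution}~ii).

On each face the terms containing $\partial\ln J$ cancel. What remains is a positive multiple of $\int|\Phi|^2(\partial f/f-\partial w/w)$, which is non-negative by lemma~\ref{supersolution}~iii). We obtain
\[
\A_4[\Phi]-\|\Phi\|^2\ge\int_\Bulk\frac{\Lop w}w|\Phi|^2+4\int\Big(\frac{\Lop f}f\,\|\Phi\|^2_{L^2(\Sp^5)}+\frac{(\A_3-4)[\Phi]}{\rho^2}\Big),
\]
where the last integral is over the variables $\alpha$ and $y/|y|$ of the cap. Since $\Lop w/w$ is bounded, this inequality extends by density to all $\Phi$ in the form domain that vanish near $\Sigma$. If $P\Phi=0$, we conclude with lemma~\ref{spectrum}, \eqref{capfunction} and lemma~\ref{supersolution}~i).
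\end{proof}

The next proposition is the form in which this estimate will be used.

\begin{prop}\label{observability}
For every $\sigma_1>0$ there are $C>0$ and $\delta_0\in(1,2)$ such that
\[
\|\Phi\|\le C\big(|B_+\Phi|+|B_-\Phi|+\|(\Lambda-s^2)\Phi\|\big)
\]
for all $\Phi\in\Dom(\Lambda)$, $|\Re s|\le\delta_0$ and $|\Im s|\le\sigma_1$.
\end{prop}

\begin{proof}
Suppose not. By lemma~\ref{angular}~ii) and iii), there are then $\Phi\ne0$ and $s$ with $|\Re s|\le1$ such that $\Lambda\Phi=s^2\Phi$ and $B_\pm\Phi=0$. By lemma~\ref{angular}~i), $s^2$ is real, so $s^2\le1$.

The Efimov component $g$ solves a homogeneous ordinary differential equation in the cap. By \eqref{boundaryvalues} we have $|g(\alpha)|\le C\alpha^{3/2}\|g\|_{L^2(0,\alpha)}$. Hence $g$ vanishes near $0$, and therefore in the whole cap.

With the cutoffs $m_\epsilon$ of lemma~\ref{angular}, proposition~\ref{positivity} and \eqref{ims} now give
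\[
\int\varpi\,m_\epsilon^2|\Phi|^2\le(s^2-1)\|m_\epsilon\Phi\|^2+\|\Phi\nabla m_\epsilon\|^2 .
\]
The last term tends to zero, because $\Phi^\perp/\rho\in L^2$. Thus $\Phi=0$, a contradiction.
\end{proof}

\section{Estimate of the deficiency vectors}\label{deficiency}

Let $u=R^{-7/2}U$ belong to the fixed partial wave and satisfy $S_\kappa^*u=zu$. By section~\ref{contact}, $u\in\Form$ and $\Hc u=zu$. Because of the fast trimers we cannot expect $U'$ to be locally square integrable. We do gain half a derivative, by a local smoothing effect of Kato's type.

\begin{lemma}\label{smoothing}
Let $|z|=1$ and $\chi\in C_c^\infty(\R)$. Then, for all $T\in\R$,
\[
\|\chi(\cdot-T)\,U\|_+\le C(1+e^{-T})\,\|u\|_{L^2(R>ce^T)} .
\]
\end{lemma}

\begin{proof}
The function $e^{7T/2}u(e^T\,\cdot)$ solves the same problem with $z$ and $\kappa$ replaced by $e^{2T}z$ and $e^T\kappa$. So it suffices to prove
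\begin{equation}\label{scaleone}
\|\chi U\|_+^2\le C(1+|z|)\,\|u\|^2_{L^2(R>c)}
\end{equation}
for all $z\in\C$, with $C$ independent of $z$ and $\kappa$. For $u-u^E$ this follows from lemma~\ref{local}.

To treat $u^E$, write $\vartheta Pu=\rho^{-5/2}r^{-1}W(\rho,r)\varphi_0Y_L^M$ with $r=|y|$, and extend $W$ by zero to the quadrant. Let $h$ be the self-adjoint realization of $-\partial_\rho^2-(s_0^2+\frac14)\rho^{-2}$ in $L^2(0,\infty)$ with boundary behaviour $\rho^{1/2}\sin(s_0\ln\kappa\rho)$. Testing the equation for $u$ against \eqref{core} gives, in the weak sense,
\[
-\partial_r^2W+hW=f .
\]
Here $f$ is the sum of $(z-L(L+1)r^{-2})W$ and a commutator supported where $\vartheta'\ne0$. By the interior elliptic estimate, for any fixed $r_0>0$,
\[
\|f\|_{L^2(r>r_0)}\le C(1+|z|)\|u\|_{L^2(R>r_0/2)} .
\]
Choose $r_0$ and a compact interval $I\subset(r_0,\infty)$ such that $r\in I$ on $\Cone\cap\operatorname{supp}\chi(\ln R)$. In the rest of the proof, norms of $W$ and $f$ are taken over $r>r_0$.

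In the spectral representation of $h$ the equation becomes $-W''+\mu W=f$ with $\mu\in\R$. With $\lambda=(1+|\mu|)^{1/2}$, we claim that
\begin{equation}\label{ode}
\int_I\big(|W'|^2+\lambda^2|W|^2\big)\,dr\le C\lambda\,\|W\|\big(\|W\|+\|f\|\big).
\end{equation}
For $\mu\ge-1$, multiply the equation by $\bar W$ and a cutoff, and integrate by parts. For $\mu<-1$ we start from
\[
\|W'\|^2\le C\|W\|\,\|W''\|\le C\big(\lambda^2\|W\|^2+\|W\|\,\|f\|\big).
\]
This proves \eqref{ode} if $\|f\|\ge\lambda^2\|W\|$. Otherwise it gives $\|W'\|\le C\lambda\|W\|$. The function $|W'|^2+|\mu||W|^2$ is integrable and has derivative $-2\Re\bar W'f$. It is therefore bounded by $2\|W'\|\,\|f\|$, and \eqref{ode} follows again.

For $j\ge0$ let $W_j$ and $f_j$ be the spectral components with $2^j\le\lambda<2^{j+1}$, and put $e_j=\|W_j\|(\|W_j\|+\|f_j\|)$. The sum $\sum e_j$ is bounded by the right side of \eqref{scaleone}. For $k\in\Dom(h)$, multiplying $hk$ by $\rho^2\bar k$ and a cutoff gives
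\[
\|\rho k'\|^2_{L^2(0,\rho_1)}\le C_{\rho_1}\|k\|\big(\|k\|+\|hk\|\big).
\]
Now regard $V_j=\chi W_j$ as a function of $(t,\alpha)$ in the cone. Since $\partial_t=\rho\,\partial_\rho+r\,\partial_r$, we get
\[
2^j\|V_j\|^2+2^{-j}\|\partial_tV_j\|^2\le Ce_j .
\]
Finally $\sum_j(2^j+2^{-j}\sigma^2)^{-1}\le C\langle\sigma\rangle^{-1}$. The Cauchy--Schwarz inequality at fixed $\sigma$ then yields $\|\sum_jV_j\|_+^2\le C\sum_je_j$.
\end{proof}

We next express the three-body condition in the variable $t$. Put $\omega=-\kappa^{2is_0}$. Let $\Phi_\pm\in\Dom(\Lambda)$ be supported in the caps, lie in the range of $P$ there, and have Efimov components $\vartheta(\alpha)(\sin\alpha)^{1/2\pm is_0}$. We call \emph{test functions} the functions
\begin{equation}\label{tests}
\Theta=\theta(t)\,\Phi\qquad\text{and}\qquad\Theta=\theta(t)\big(\omega e^{2is_0t}\Phi_++\Phi_-\big),
\end{equation}
where $\theta\in C_c^\infty(\R)$ and $\Phi\in\Dom(\Lambda)$ vanishes near $\Sigma$.

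In the first case $R^{-7/2}\Theta\in\Dom_0$. In the second case $R^{-7/2}\Theta=\Sym(a(R)\vartheta\,\psi_\kappa Y_L^M)$ with $a\in C_c^\infty(0,\infty)$. Near $\Sigma$ this differs from an element of $\Dom_\kappa$ by $(a(R)-a(|y|))\psi_\kappa Y_L^M$. The factor in parentheses is smooth and $O(\rho^2)$, so cutting this difference off at $\rho\sim\epsilon$ changes it by $O(\epsilon)$ in the graph norm. Hence $R^{-7/2}\Theta\in\Dom(\overline{S_\kappa})$.

We say that $V\in L^2_{\rm loc}(\R;\hs)$ is a \emph{solution with source} $F$ if
\[
\int\langle-\Theta''+\Lambda\Theta,V\rangle\,dt=\langle\Theta,F\rangle
\]
for all test functions. Thus $U$ is a solution with source $ze^{2t}U$. If $m(t)$ is smooth, then $mV$ is a solution with source $mF-2m'V'-m''V$. We write $V_\delta=e^{\delta t}V$ and $F_\delta=e^{\delta t}F$. From now on $\delta_0$ is the number given by proposition~\ref{observability} for $\sigma_1=1$.

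\begin{prop}\label{balance}
Let $0<\delta\le\delta_0$, and let $V$ be a solution with source $F$ such that $V_\delta\in H^{1/2}$ and $F_\delta\in H^{-1/2}$. Then $\hat V_\delta(\sigma)\in\Dom(\Lambda)$ for almost every $\sigma$. The functions
\[
e(\sigma)=\Im\langle\hat V_\delta(\sigma),\hat F_\delta(\sigma)\rangle,\qquad\Nf(\sigma)=4s_0\int_{\sigma-2s_0}^\sigma|B_-\hat V_\delta(\sigma')|^2d\sigma'\ge0
\]
satisfy
\begin{equation}\label{flux}
\Nf'(\sigma)=2\delta\sigma\|\hat V_\delta(\sigma)\|^2-e(\sigma),\qquad\Nf(\pm\infty)=0 .
\end{equation}
Moreover, with $C$ independent of $\delta$,
\begin{equation}\label{carleman}
\|V_\delta\|_+\le\frac C\delta\|F_\delta\|_-,\qquad\sup\Nf\le\frac C\delta\|F_\delta\|_-^2 .
\end{equation}
\end{prop}

\begin{proof}
Let $s=-\delta+i\sigma$. We use the test functions of the first kind, with $\Phi$ in a countable set that is dense for the graph norm. Together with the regularity statement of section~\ref{contact}, they show that for almost every $\sigma$
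\[
\hat V_\delta(\sigma)\in\Dom(\Lambda),\qquad(\Lambda-s^2)\hat V_\delta=\hat F_\delta .
\]
By lemma~\ref{angular}~ii),
\begin{equation}\label{integrable}
\int|B_\pm\hat V_\delta|^2\langle\sigma\rangle^{-1}d\sigma<\infty .
\end{equation}
The test functions of the second kind and lemma~\ref{angular}~i) then give the shift relation
\begin{equation}\label{shift}
B_+\hat V_\delta(\sigma)=\omega\,B_-\hat V_\delta(\sigma-2s_0).
\end{equation}
By lemma~\ref{angular}~i) with $\Psi=\Phi=\hat V_\delta$, and since $\Im s^2=-2\delta\sigma$,
\[
4s_0\big(|B_+\hat V_\delta|^2-|B_-\hat V_\delta|^2\big)=\Im\langle\hat V_\delta,\Lambda\hat V_\delta\rangle=-2\delta\sigma\|\hat V_\delta\|^2+e .
\]
In view of \eqref{shift}, this is the equation in \eqref{flux}. Its right side is integrable, so $\Nf$ has limits at $\pm\infty$. They vanish by \eqref{integrable}.

Integrating \eqref{flux} from $+\infty$ and from $-\infty$ towards $0$, and using $\Nf\ge0$, we obtain
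\[
\sup\Nf\le\|e\|_{L^1},\qquad2\delta\int|\sigma|\,\|\hat V_\delta\|^2d\sigma\le\|e\|_{L^1}\le\|V_\delta\|_+\|F_\delta\|_- .
\]
For the low frequencies, proposition~\ref{observability} and \eqref{shift} give
\begin{equation}\label{low}
\int_{|\sigma|\le\sigma_1}\|\hat V_\delta\|^2d\sigma\le C_{\sigma_1}\Big(\int_{|\sigma|\le\sigma_1+2s_0}\Nf\,d\sigma+\|F_\delta\|_-^2\Big).
\end{equation}
This holds for $\sigma_1=1$, and for every $\sigma_1$ if $\delta\le1$. Therefore
\[
\|V_\delta\|_+^2\le C\delta^{-1}\|V_\delta\|_+\|F_\delta\|_-+C\|F_\delta\|_-^2,
\]
which implies \eqref{carleman}.
\end{proof}

\section{Proof of the main results}\label{proofs}

\begin{proof}[Proof of theorem~\ref{main}]
Let $S_\kappa^*u=zu$ with $z=\pm i$ and with $u$ in a fixed partial wave. We have to show that $u=0$. Fix $T\in\R$ and a smooth real $\chi$, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Put $\chi_T=\chi(\cdot-T)$. Then $V=\chi_TU$ is a solution with source
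\[
F=ze^{2t}V+F^0,\qquad F^0=-2\chi_T'U'-\chi_T''U .
\]
We have $\int e^{2t}\|U\|^2dt=\|u\|^2$. By lemma~\ref{smoothing}, $F^0$ belongs to $H^{-1/2}$, and it has compact support. Hence $F_\delta\in H^{-1/2}$ for all $\delta\ge-1$. For each $k\in\mathbb N_0$, the set $\{t^kF_\delta\,|\,0\le\delta\le\delta_0\}$ is compact in $H^{-1/2}$. In the first two steps constants may depend on $u$ and $T$.

\emph{Step 1.} We show that
\begin{equation}\label{stepone}
\|V_\delta\|_+\le C/\delta\qquad\text{for }0<\delta\le\delta_0 .
\end{equation}
By \eqref{carleman} it suffices to prove that $V_\delta\in H^{1/2}$. For $\delta=\delta_0>1$ this follows by summing the estimate of lemma~\ref{smoothing} over unit intervals.

Assume $V_\delta\in H^{1/2}$. Let $m=(e^t+\epsilon)^{-\gamma}$ with $0<\gamma<\min(1,\delta)$. Then $\tilde V=mV$ satisfies $\tilde V_\delta\in H^{1/2}$ and has source
\[
\tilde F=mF-2\frac{m'}m\tilde V'+\Big(2\frac{m'^2}{m^2}-\frac{m''}m\Big)\tilde V .
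\]
The function $m'/m$ and its derivatives are $O(\gamma)$, and $me^{\gamma t}$ is bounded in $C^1$, uniformly in $\epsilon$. Therefore \eqref{carleman} gives
\[
\|\tilde V_\delta\|_+\le\frac C\delta\big(\|F_{\delta-\gamma}\|_-+\gamma\|\tilde V_\delta\|_+\big).
\]
We take $\gamma=c\delta$, with $c$ small and independent of $\delta$, and absorb the last term. Letting $\epsilon\to0$ gives $V_{(1-c)\delta}\in H^{1/2}$. Iterating, and recalling that $V$ vanishes for large $t$, we obtain \eqref{stepone}.

\emph{Step 2.} We show that
\begin{equation}\label{steptwo}
\lim_{\delta\to0}\ \delta\int|\sigma|\,\|\hat V_\delta\|^2d\sigma=0 .
\end{equation}
Taking $\delta=1/n$ in \eqref{stepone}, we see that the $H^{1/2}$ norm of $V$ on a unit interval around $t=-n$ is $O(n)$. So $\|(1+t^2)^{-2}V_\delta\|_+\le C$ uniformly for $0<\delta\le1$. If $m(\sigma)$ is smooth and real and $m'$ has compact support, it follows that
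\begin{equation}\label{pairing}
\Big|\int m\,e\,d\sigma\Big|\le C\sup_{0\le\delta\le1}\big\|\langle\sigma\rangle^{-1/2}(1-\partial_\sigma^2)^2(m\hat F_\delta)\big\|_{L^2}=:\mathcal E(m)<\infty .
\end{equation}
On the other hand, \eqref{flux} gives
\begin{equation}\label{tested}
\int m'\,\Nf\,d\sigma+2\delta\int m\,\sigma\|\hat V_\delta\|^2d\sigma=\int m\,e\,d\sigma .
\end{equation}

We begin with the high frequencies. Let $m_0$ be smooth and non-decreasing, equal to $0$ on $(-\infty,\frac12]$ and to $1$ on $[1,\infty)$. We use \eqref{tested} with the non-decreasing odd function $m_{\sigma_1}(\sigma)=m_0(\sigma/\sigma_1)-m_0(-\sigma/\sigma_1)$ and obtain
\begin{equation}\label{high}
2\delta\int_{|\sigma|\ge\sigma_1}|\sigma|\,\|\hat V_\delta\|^2d\sigma\le\mathcal E(m_{\sigma_1}).
\end{equation}
By the compactness noted above, $\mathcal E(m_{\sigma_1})\to0$ as $\sigma_1\to\infty$.

For the low frequencies, fix $\sigma_1$. Choose a non-decreasing $m$ that vanishes near $-\infty$ and has $m'=1$ on $\{|\sigma|\le\sigma_1+2s_0\}$. The second integrand in \eqref{tested} is negative only on a bounded interval. By \eqref{low} and \eqref{carleman}, the integral of $\|\hat V_\delta\|^2$ over that interval is $O(1/\delta)$. Hence \eqref{pairing} and \eqref{tested} show that $\int m'\Nf$ is bounded uniformly in $\delta$. By \eqref{low} again, so is $\int_{|\sigma|\le\sigma_1}\|\hat V_\delta\|^2$. Together with \eqref{high}, this proves \eqref{steptwo}.

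\emph{Step 3.} By \eqref{tested} with $m=1$ and \eqref{steptwo}, $\Im\langle V_\delta,F_\delta\rangle\to0$ as $\delta\to0$. Computing this limit from the definition of $F$, we find
\[
\Im z\int\chi_T^2\,e^{2t}\|U\|^2dt=-\Im\langle V,F^0\rangle .
\]
For $T\ge0$, lemma~\ref{smoothing} bounds the modulus of the right side by $C\|u\|^2_{L^2(R>ce^T)}$, with $C$ independent of $T$. Letting $T\to\infty$ gives $u=0$.
\end{proof}

\begin{proof}[Proof of theorem~\ref{universal}]
Let $\Dom$ be the set of $v\in\Dom(H_\kappa)$ for which there are $v_n\in\Dom(H_n)$ with $v_n\to v$ and $H_nv_n\to H_\kappa v$. It is closed in the graph norm. For $v\in\Dom$ one has $(H_n\mp i)^{-1}(H_\kappa\mp i)v\to v$. By theorem~\ref{main} it therefore suffices to show that $\Dom$ contains $\Dom_0$ and $\Dom_\kappa$.

If $\Hc_n=\Hc$, then $\Dom_0\subset\Dom$ by (a). In the case of potentials let $J_n$ be the product over all pairs of $\varepsilon_n^{-1}j(d/\varepsilon_n)$, where $d$ is the distance from the plane of the pair. For smooth $\phi$,
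\[
\Hc_n(J_n\phi)=J_n\big(-\Delta\phi-2\nabla\ln J_n\cdot\nabla\phi+\mathcal V_n\phi\big),\qquad\mathcal V_n=\Hc_nJ_n/J_n .
\]
Let $\phi$ be symmetric with compact support in $X_4\setminus\Sigma$. By section~\ref{contact}, the expression in parentheses is bounded uniformly for large $n$. Moreover $J_n\le CJ$, and $J_n=J$ at distance more than $\varepsilon_n$ from the planes. By dominated convergence $J\phi\in\Dom$. Such functions are dense in $\Dom_0$ for the graph norm, so again $\Dom_0\subset\Dom$.

Now let $v=\Sym(k\otimes a)$ with $k=\zeta\psi_\kappa$, as in \eqref{core}. Put $k_n=(K_n-i)^{-1}(K_\kappa-i)k$. By hypothesis, $k_n\to k$ and $K_nk_n\to K_\kappa k$. Choose a radial cutoff $\tilde\zeta$, equal to $1$ in a neighbourhood of $\operatorname{supp}\zeta$, such that $\operatorname{supp}(\tilde\zeta\otimes a)\subset\Cone$.

By (a), $\Hc_nk_n=K_nk_n$ for $\rho>r_n$. Outside $\operatorname{supp}\zeta$, both $k_n$ and $K_nk_n$ tend to zero in $L^2$. By \eqref{ims}, with the weight $J_n$ in the case of potentials, $\partial_\rho k_n\to0$ in $L^2(\operatorname{supp}(1-\tilde\zeta))$. Here we use that $\rho\,\partial_\rho\ln J_n$ is uniformly bounded. Using (a) and a cutoff at infinity, we conclude that $(1-\tilde\zeta)k_n$ belongs to $\Dom(K_n)$ and tends to zero in the graph norm.

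Hence $\tilde\zeta k_n\to k$ and $K_n\tilde\zeta k_n\to K_\kappa k$. By (b), the sequence $v_n=\Sym(\tilde\zeta k_n\otimes a)$ shows that $v\in\Dom$.
\end{proof}

\appendix
\section{}

\subsection{Properties of the two-body interaction}\label{contact}
A point of $X_N\setminus\Sigma$ lies on at most two planes. If it lies on two, they belong to disjoint pairs and have orthogonal normal spaces. Near such a point $J$ equals $(d_{12}d_{34})^{-1}$, say, times a smooth positive function. That function is even in $x_1-x_2$ and in $x_3-x_4$, and so is every smooth symmetric $\phi$. Their derivatives normal to a plane therefore vanish on it. This shows that $\mathcal V$ and $\nabla\ln J\cdot\nabla\phi$ are locally bounded. The same argument applies to $J_n$, uniformly for large $n$, because $|\nabla\ln j|\le C/|x|$. The following facts hold on $X_N\setminus\Sigma$, and those on forms and regularity also hold on the unit sphere.

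\emph{Density and compactness.} Locally $J^2$ is a Muckenhoupt $A_2$ weight. Hence smooth $\phi$ are dense in the weighted Sobolev space \cite{Ki}, and its local embedding into the weighted $L^2$ space is compact \cite{HK}. In polar coordinates around a plane, the weight cancels the radial Jacobian. The one-dimensional trace inequality then defines the charge $\xi$ of any $u\in\Form$, and shows that $\int|\xi|^2$ is locally form bounded with relative bound zero.

\emph{Identities.} Let $Z$ be smooth off the planes, with $Z/J$ locally Lipschitz, $\Delta Z/J$ locally bounded, and a differentiable expansion \eqref{expansion}. Green's formula outside thin tubes around the planes gives, for $u\in\Form_c$,
\begin{equation}\label{greenplane}
Q(u,Z)=\int\bar u\,(-\Delta Z)-4\pi\sum_{i<j}\int_{\pi_{ij}}\bar\xi_u\,\eta_Z .
\end{equation}
This identifies the boundary condition of $\Hc$ as $\eta=0$. If $Z>0$ and $u=J\phi$, then off the planes
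\begin{equation}\label{substitution}
J^2|\nabla\phi|^2+\mathcal V|u|^2=Z^2\Big|\nabla\frac uZ\Big|^2-\frac{\Delta Z}Z|u|^2+\operatorname{div}\Big(|u|^2\nabla\ln\frac ZJ\Big).
\end{equation}
For a real Lipschitz $\zeta$ with compact support in $X_N\setminus\Sigma$, we have the localization formula
\begin{equation}\label{ims}
Q[\zeta u]=\Re\langle\zeta u,\zeta\,\Hc u\rangle+\|u\nabla\zeta\|^2 .
\end{equation}

\emph{Regularity.} Suppose that $u,f\in L^2_{\rm loc}$ and $\langle\Hc v,u\rangle=\langle v,f\rangle$ for all $v\in\Dom_0$. Then $u\in\Form$ and $\Hc u=f$. Indeed, let $K$ be the Dirichlet realization of $Q$ in a symmetric open set $O\Subset X_N\setminus\Sigma$, and let $\zeta\in C_c^\infty(O)$ be symmetric. For $v\in\Dom(K)$ we have $\zeta v\in\Dom_0$, and $\|[\Hc,\zeta]v\|$ is bounded by the form norm of $v$. So the functional $v\mapsto\langle Kv,\zeta u\rangle$ is bounded in the form norm. This means that $\zeta u$ lies in the form domain of $K$.

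\emph{A core.} The functions $J\phi$ with $\phi\in C_c^\infty(X_N\setminus\Sigma)$ symmetric are dense in $\Dom_0$ for the graph norm. By a symmetric partition of unity this is a local statement. Locally $\Hc$ is a tensor sum of a free Laplacian and at most two copies of the resonant point interaction, acting on even functions in $\R^3$. That operator is the Neumann Laplacian for $|x|u$ in the $s$-wave, and it is free and in the limit point case in the other partial waves. So the functions $\phi/|x|$ with $\phi\in C_c^\infty(\R^3)$ even form a core for it. Products of cores span a core of the tensor sum.

\subsection{Rescaled three-body regularizations}\label{cycle}
Let $N=3$. On $\Form_c$ we consider the form
\[
\mathfrak k[u]=Q[u]+\int V_3|u|^2+4\pi\sum_{i<j}\int_{\pi_{ij}}\beta(\rho)\,|\xi|^2 ,
\]
which describes a three-body potential $V_3$ and the boundary condition $\eta=\beta\xi$. We assume that $V_3$ and $\beta$ are real, vanish for $\rho\ge1$ and are bounded away from the origin, and that $V_3$ is symmetric. We also assume that the collapse is prevented, in the sense that
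\begin{equation}\label{hardy}
\mathfrak k[u]\ge c\,\|u/\rho\|^2\qquad\text{for }u\text{ supported near the origin.}
\end{equation}
By localization, $\mathfrak k$ is bounded from below and its form norm controls the local norms of $\Form$. Hence it is closable. Let $K$ be the associated operator, and let $K^\epsilon$ be its rescaling to range $\epsilon$, defined by $\epsilon^{-2}V_3(\cdot/\epsilon)$ and $\epsilon^{-1}\beta(\cdot/\epsilon)$.

The regularization of \cite{BCFT,FT1} corresponds to $V_3=0$ and $\beta=\frac{2\gamma}{\sqrt3}\theta(\rho)/\rho$. If $\theta=1$ near $0$, then \eqref{hardy} holds for all $\gamma$ above the critical value $\frac43-\frac{\sqrt3}\pi$ of \cite{BCFT}. Indeed, in the proof of lemma~\ref{spectrum} one replaces $E_\ell$ by $E_\ell+\frac{2\gamma}{\sqrt3}f(\frac\pi2)$. This has no zero with $\nu^2\le0$ as soon as $\frac6\pi+2\sqrt3\,\gamma>\frac8{\sqrt3}$. The radial Hardy inequality in $\R^6$ then gives \eqref{hardy}.

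\begin{prop}\label{limitcycle}
There is $\kappa_0>0$, depending on $V_3$ and $\beta$, with the following property. If $\epsilon_n\to0$ and $(\kappa_0/\epsilon_n)^{2is_0}\to\kappa^{2is_0}$, then $K^{\epsilon_n}\to K_\kappa$ in the strong resolvent sense.
\end{prop}

\begin{proof}
We first construct a zero-energy solution. Put $\mathfrak k^\sharp[u]=\mathfrak k[u]+s_0^2\|Pu\|^2_{\rho>2}$. By localization, \eqref{hardy} and lemma~\ref{spectrum},
\[
\mathfrak k^\sharp[u]+C\|u\|^2_{\rho<2}\ge c\big(\|u/\rho\|^2+\|Pu\|^2\big).
\]
The completion of $\Form_c$ for the left side is compactly embedded in $L^2(\rho<2)$. So on this space $\mathfrak k^\sharp$ is represented by a self-adjoint Fredholm operator.

Let $\mathsf e(u)=\langle\varphi_0,u(2\,\cdot)\rangle_{L^2(\Sp^5)}$. If the kernel of $\mathfrak k^\sharp$ contains an element with $\mathsf e\ne0$, let $\psi$ be a real one. Otherwise let $\psi$ be a real solution of $\mathfrak k^\sharp(\psi,\cdot)=\mathsf e$. In both cases $P\psi$ does not vanish identically on $1<\rho<2$. In the second case, if it did, it would also vanish for $\rho>2$ by coercivity, and this contradicts the equation at $\rho=2$.

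We now redefine $P\psi$ for $\rho>2$ by continuing it as a solution of $\Hc P\psi=0$. Then $\mathfrak k(v,\psi)=0$ for all $v\in\Form_c$. After normalization, $P\psi=\psi_{\kappa_0}$ for $\rho>1$, with some $\kappa_0>0$. Since $(1-P)\psi/\rho\in L^2$, the other channels contain only the decaying powers $\rho^{-2-\nu}$, with $\nu>11/4$.

The functions $k_n=\pm\zeta\,\epsilon_n^{-2}\psi(\cdot/\epsilon_n)$ belong to $\Dom(K^{\epsilon_n})$, and $K^{\epsilon_n}k_n$ is a commutator term supported where $\zeta'\ne0$. With suitable signs, $k_n\to\zeta\psi_\kappa$ and $K^{\epsilon_n}k_n\to K_\kappa\zeta\psi_\kappa$ in $L^2$. On any other generator of the core of $K_\kappa$, the two operators agree for large $n$. We conclude as in the proof of theorem~\ref{universal}.
\end{proof}

With $K_n=K^{\epsilon_n}$ and $r_n=\epsilon_n$, conditions (a) and (b) define a real symmetric four-boson operator, which we extend by zero in the remaining neighbourhood of the origin. It has self-adjoint extensions by von Neumann's theorem, so operators $H_n$ satisfying (a) and (b) exist. By proposition~\ref{limitcycle} and theorem~\ref{universal}, every such sequence converges to $H_\kappa$ along $\epsilon_n=(\kappa_0/\kappa)\,e^{-n\pi/s_0}$.

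\end{document}
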